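# A power saving in the Mizohata–Takeuchi inequality for the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carbery, Iliopoulou and Wang proved the planar Mizohata–Takeuchi inequality with a loss of $R^{1/3+\epsilon}$. The exponent $1/3$ is the limit of wave packet methods, and it is sharp for generic convex $C^2$ curves. We prove that for the circle the loss is $O(R^{1/3-c})$ for an absolute $c>0$.

## 1. Introduction

For a hypersurface $\Sigma\subset\mathbb R^n$, write $e(t)=e^{2\pi it}$ and $Eg(x)=\int_\Sigma e(x\cdot\xi)g(\xi)\,d\sigma(\xi)$. Let $\mathcal C_\Sigma(R)$ be the least constant such that
$$\int_{B_R}|Eg|^2w\le \mathcal C_\Sigma(R)\,\|Xw\|_\infty\|g\|_2^2$$
for all $g$ and all $w\ge0$. Here $\|Xw\|_\infty$ is the supremum of the integrals of $w$ over lines.

**Previous results.**

- Carbery, Iliopoulou and Wang [CIW] proved $\mathcal C_\Sigma(R)\lesssim_\epsilon R^{\frac{n-1}{n+1}+\epsilon}$ for strictly convex $C^2$ hypersurfaces with nonvanishing curvature. This has remained the best upper bound for general weights, including for the circle; see [Sh]. Kim and Wang [KW] obtained the same exponent for the hyperbolic paraboloid in $\mathbb R^3$.
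- Guth showed that local constancy and local orthogonality alone cannot give a smaller exponent [CIW, §7].
- Cairo [C] showed that $\mathcal C_\Sigma(R)$ is unbounded. Cairo and Zhang [CZ] showed that the exponent $\frac{n-1}{n+1}$ is attained by arbitrarily small $C^2$ perturbations of any such $\Sigma$. Gottlieb Fenves [F] showed that this behaviour is generic.
- Cairo, Gottlieb Fenves, Kovač, Oliveira, Zakharov and Zhang [CF+] proved $\mathcal C_\Sigma(R)\gtrsim R^{\alpha}$, with a small $\alpha>0$, for all smooth curved hypersurfaces.

Thus the optimal exponent for the circle was known to lie in $(0,1/3]$. We show that it is strictly less than $1/3$.

**Theorem 1.** *There are absolute constants $c,C>0$ such that, for all $R\ge1$, $g\in L^2(S^1)$ and $w\ge0$,*
$$\int_{B_R}|Eg|^2w\le C R^{1/3-c}\,\|Xw\|_\infty\|g\|_2^2 .$$

A linear change of variables gives the same result for ellipses. By [CZ], it is false for some curves arbitrarily $C^2$-close to the circle, so a restriction on the curve is necessary. Our $c$ is very small and we do not compute it. We make no claim for the parabola or for $n\ge3$.

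The new ingredient is an exponential sum estimate. Let $U,V$ be closed discs of radius $1/100$ whose centres are at distance $1$. Given $\lambda$ and $K$, put
$$\delta=\lambda^{-1/2},\qquad \mathcal K(z)=|z|^{-1/2}e(\lambda|z|).$$
A finitely supported positive measure $\mu$, with total mass $\|\mu\|$, is *admissible* if for all $x$
$$\mu(B(x,u))\le u/K\quad(\delta\le u\le 1/K),\qquad \mu(B(x,u))\le K^{-3/2}u^{1/2}\quad(1/\lambda\le u\le 1/K).\tag{1}$$

**Theorem 2.** *There is $\epsilon_0\in(0,1/100)$ with the following property. Let $\lambda$ be large and $\lambda^{\epsilon_0/10}\le K\le\lambda^{\epsilon_0}$. If $\mu$ on $U$ and $\nu$ on $V$ are admissible and $|a|,|a'|\le1$, then*
$$\Big|\iint a(p)a'(q)\mathcal K(p-q)\,d\mu(p)\,d\nu(q)\Big|\le K^{-2/3}(\|\mu\|+\|\nu\|).$$

A factor $K^{-1/2}$ here would only reproduce the exponent $1/3$.

**Method and credit.** If Theorem 2 fails, Hölder's inequality produces many phases $\lambda\sum\pm|p-q_j|$ that show no cancellation in $p$. We show that such phases are essentially determined by their values near a single line. Counting them forces $\mu$ and $\nu$ to concentrate near curves (§4). On those curves the distance to many different points would then be a rational function, which is impossible (§5).

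The combination of Hölder's inequality and Taylor expansion comes from Vinogradov's method. We also use the Halász–Montgomery argument, Kaufman's averaging over directions, and a heavy/light tube decomposition as in [GIOW]. Step 2 of §5 is in the spirit of [OSW], and Lemma 6 is in the spirit of [SZ].

## 2. Theorem 2 implies Theorem 1

In this section $\lesssim$ may hide factors $C_\epsilon R^\epsilon$, and rapidly decaying errors are omitted. We use two results of [CIW], its main theorem and its small cap lemma:
$$\int_{B_R}|Eg|^2W\lesssim\sup_{\mathbf T}\Big(\int_{\mathbf T}W^{3/2}\Big)^{2/3}\|g\|_2^2,\tag{2}$$
$$\int_{B_R}|Eg|^2W\lesssim (R/s^2)^{1/3}\|XW\|_\infty\|g\|_2^2.\tag{3}$$
In (2), $\mathbf T$ ranges over $R^{1/2}\times R$ rectangles with direction in $\operatorname{supp}g$. In (3), $g$ is supported in an arc of length $1/s$, where $1\le s\le R^{1/2}$.

Let $R$ be large, $f=Eg$ and $\|g\|_2=\|Xw\|_\infty=1$. In each unit square, move the mass of $w1_{B_R}$ to a point where $|f|$ is largest. After division by a constant, $w$ is a finitely supported measure giving mass at most $s$ to every strip of width $s\ge1$. Set
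$$H=R^{\epsilon_0/204},\qquad K_0=H^{102},\qquad \rho\sim R^{2/3}/H\ \text{ dyadic},\qquad N=\rho^{1/2}.$$
We prove $\int|f|^2dw\lesssim H^{-1/3}R^{1/3}$, which gives Theorem 1.

**Localisation.** For a square $Q$ of side $s\le R$, let $\phi_Q$ be an adapted Schwartz function with $|\phi_Q|\ge1$ on $Q$ and spectrum in $B(0,1/(10s))$. The Agmon–Hörmander inequality gives $\sum_Q\|f\phi_Q\|_2^2\lesssim R$, summed over a grid covering $\operatorname{supp}w$.

Suppose that $\int|Eh(ux)|^2dw'(x)\le A\|h\|_2^2$ for all $h$ and all $u\in[1/2,2]$. Polar coordinates and Cauchy–Schwarz give
$$\int|F|^2dw'\lesssim As^{-1}\|F\|_2^2\tag{4}$$
whenever $\widehat F$ is supported within $\min(1/2,O(1/s))$ of $S^1$.

In particular, suppose $w'$ lives on $Q$ and $w'(B(x,r))\lesssim Hr^{1/2}$ for $1\le r\le s$. Then $TT^*$, Schur's test and $|\widehat\sigma(z)|\lesssim(1+|z|)^{-1/2}$ allow $A\lesssim H$.

**Step 1: heavy squares.** For $s=1,2,4,\dots,\rho$, select the dyadic $s$-squares with $w(Q)>Hs^{1/2}$. The strip bound forces $s\ge H^2$. Let $w_s$ be the restriction of $w$ to the selected $s$-squares, minus all smaller selected squares. Then $w_s(B(x,r))\lesssim Hr^{1/2}$ for $1\le r\le s$.

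Let $W=\sum|\phi_Q|^2$, summed over the selected $s$-squares. The strip bound gives $\|XW\|_\infty\lesssim s^{3/2}/H$. Since $W$ has spectrum in $B(0,1/s)$, the pieces of $f$ from arcs of length $\max(1/s,R^{-1/2})$ are almost orthogonal in $L^2(W)$. By (4) and (3),
$$\int|f|^2dw_s\lesssim \frac Hs\int|f|^2W\lesssim s^{1/2}\max(1,R/s^2)^{1/3}\lesssim H^{-1/3}R^{1/3}.$$
The remainder $w_0=w-\sum_s w_s$ satisfies $w_0(B(x,r))\lesssim Hr^{1/2}$ for $1\le r\le\rho$.

**Step 2: heavy tubes.** Write $f=\sum f_\vartheta$ over arcs of length $\sim1/N$. For each $\vartheta$, tile the plane by strips $T$ of width $N$ in direction $\vartheta$. Take an adapted Schwartz partition of unity $\chi_T\ge0$ in the transverse variable, with frequencies $O(1/N)$.

For each $\rho$-square $Q$, put $F_{Q,T}=f_\vartheta\phi_Q\chi_T$. Its spectrum lies in an $O(1/N)\times O(1/\rho)$ box around $\vartheta$. Call $(Q,T)$ *heavy* if $w_0(Q\cap HT)>H^6$, and *light* otherwise.

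Let $Y_\vartheta$ be the union of the sets $HQ\cap HT$ over the heavy pairs of direction $\vartheta$. By the strip bound, an $R^{1/2}\times R$ rectangle with direction in $\vartheta$ meets $O(H^{-5}R^{1/2})$ of these sets. Each has area $O(H^2\rho^{3/2})$. By (4), orthogonality and (2), the heavy pairs contribute
$$\lesssim\frac H\rho\sum_\vartheta\int_{Y_\vartheta}|f_\vartheta|^2\lesssim \frac H\rho\,(H^{-3}R^{1/2}\rho^{3/2})^{2/3}=H^{-1}R^{1/3}.$$

Call $x\in Q$ *poor* if $x\in HT$ for at most $H^{-8}N$ light pairs $(Q,T)$. By Cauchy–Schwarz and Bernstein's inequality, the light pairs contribute, at poor points,
$$\lesssim H^{-8}N\cdot H^6\rho^{-3/2}\sum_{Q,T}\|F_{Q,T}\|_2^2\lesssim H^{-2}R/\rho\sim H^{-1}R^{1/3}.$$

Let $w_*$ be the restriction of $w_0$ to the points that are not poor. A disc of radius $r\in[N,\rho]$ meets $O(Hr)$ strips $HT$. Double counting shows that its $w_*$-mass is $O(H^{15}r/N)$.

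**Step 3: the remaining weight.** Let $w'$ be any restriction of $w_*/(CH^{15})$ to a subset of a $K_0\rho$-square, dilated by a factor in $[1/2,2]$. For a suitable constant $C$,
$$w'(B(x,r))\le r^{1/2}\ \ (1\le r\le\rho),\qquad w'(B(x,r))\le r/N\ \ (N\le r\le\rho).$$
We claim that for $|a|\le1$,
$$\iint a(x)\overline{a(y)}\,\widehat\sigma(x-y)\,dw'dw'\lesssim K_0^{5/6}\|w'\|.\tag{5}$$

Pairs at distance $O(K_0^{1/2}\rho)$ contribute $\lesssim K_0^{3/4}\|w'\|$ in absolute value. Split the others by a Whitney decomposition into products of squares. The two squares of a product lie in discs of radius $\lambda/100$ whose centres are at distance $\lambda=K\rho$, where $K_0^{1/2}\le K\le CK_0$.

After shrinking space by $\lambda$, the measure $K^{-3/2}\lambda^{-1/2}w'$ is admissible. Also
$$\widehat\sigma(z)=\sum_\pm c_\pm|z|^{-1/2}e(\pm|z|)+O(|z|^{-3/2}),$$
and the error is negligible. So Theorem 2 bounds the contribution of a product by $O(K^{3/2-2/3})$ times the $w'$-mass of its two squares. Summing gives (5).

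By duality, (5) gives $\int|Eh|\,dw'\lesssim (K_0^{5/6}\|w'\|)^{1/2}\|h\|_2$. Apply this on the dyadic level sets of $|Eh|$, as in [CZ, Lemma 2.1]. It follows that (4) holds for $w_*$ on each $K_0\rho$-square with $A\lesssim H^{15}K_0^{5/6}$. Hence
$$\int|f|^2dw_*\lesssim H^{15}K_0^{5/6}\frac R{K_0\rho}\sim H^{-1}R^{1/3}.\qquad\blacksquare$$

## 3. Tools for Theorem 2

### 3.1 Conventions and the dichotomy

By (1), an admissible measure on $U$ or $V$ has mass $O(1)$. It gives mass $O(u)$ to discs of radius $u\ge\delta$, and mass $O(1/K)$ to strips of width $1/K$. It also satisfies
$$\int\frac{d\mu(p')}{\delta+|p-p'|}\lesssim\log\lambda,\qquad\int_{|p-p'|\le2/K}\frac{d\mu(p')}{\delta+|p-p'|}\lesssim\frac{\log\lambda}K.\tag{6}$$

Put
$$S(q)=\int a(p)\mathcal K(p-q)\,d\mu(p),\qquad \tau=\lambda^{-10^{-5}}.$$
An *$\eta$-arc* is a set of the form
$$\{(y,s):|y-y_0|\le\lambda^{-\eta},\ |s-f(y)|\le\tau\}$$
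in some orthonormal coordinates. Here $f$ is holomorphic with $|f|\le\lambda^\eta$ on $|y-y_0|<2\lambda^{-\eta}$, and is real on the real axis.

Both of the following propositions assume the hypotheses of Theorem 2.

**Proposition A.** *Let $m\ge10^5$ be a multiple of $100$, let $\eta=3/m$, and let $\epsilon_0$ be small in terms of $m$. If every $\eta$-arc has $\nu$-mass less than $\lambda^{-2\eta}$, then $\int|S|\,d\nu\le K^{-3/4}\|\nu\|+K^{-2}$.*

**Proposition B.** *There is an absolute $\eta_0>0$ such that the following holds for $\epsilon_0\le\eta\le\eta_0$. If $\mu$ and $\nu$ are each supported on $O(\lambda^{2\eta})$ $\eta$-arcs and $\mathfrak m\ge\max(\|\mu\|+\|\nu\|,1/K)$, then $\int|S|\,d\nu\le K^{-0.7}\mathfrak m$.*

*Proof of Theorem 2.* Choose $m$ with $\eta=3/m\le\eta_0$, and then choose $\epsilon_0$. Put $\mathfrak m=\|\mu\|+\|\nu\|$. If $\mathfrak m<1/K$, the trivial bound suffices.

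Otherwise, greedily remove from each measure $\eta$-arcs whose remaining mass is at least $\lambda^{-2\eta}$. This stops after $O(\lambda^{2\eta})$ steps. Proposition B handles the interaction of the two removed parts. Proposition A, and its version with $U$ and $V$ exchanged, handle the rest. ∎

Each of §4 and §5 fixes integers $m\ll n$ and a loss parameter $L\ge K$, and puts $b=\lfloor\lambda^{1/n}\rfloor$. From now on, constants may depend on $m$ and $n$, and
$$A\lessapprox A'\quad\text{means}\quad A\le L^CA'\ \text{ with } C=C(m,n).$$
The exponent $\log L/\log\lambda$ is chosen last, so small that every $L^C$ that occurs is at most $b^{1/10}$. Since $\lambda$ is large, constants and powers of $\log\lambda$ are at most $K^{1/100}$.

### 3.2 Two selection lemmas

**Lemma 3.** *Let $\Lambda$ be a real additive function on a finite forest of nested intervals. Call a leaf good if $\Lambda>0$ on it and on all its ancestors. Then the sum of $\Lambda$ over the good leaves is at least its sum over all leaves.*

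*Proof.* The other leaves form a disjoint union of maximal nodes with $\Lambda\le0$. ∎

**Lemma 4.** *Let $\mu_i$ be $O(1)$ measures of mass at most $1$, let $|a_i|\le2$, and let $\nu_0$ be a probability measure. Suppose $|\int a_i(p)e(\lambda|p-q|)\,d\mu_i|\gtrapprox1$ for all $i$ and all $q\in\operatorname{supp}\nu_0$. Let $k=O(1)$. Then a set of tuples $(q_1,\dots,q_{2k})$ of $\nu_0^{2k}$-measure $\gtrapprox1$ satisfies*
$$\Big|\int e\Big(\lambda\sum_{j\le k}(|p-q_j|-|p-q_{k+j}|)\Big)d\mu_i(p)\Big|\gtrapprox1\quad\text{for all } i.$$

*Proof.* Multiply the hypotheses over $i$ and integrate in $q$. For a suitable unimodular $\zeta(q)$ this gives
$$\int\Big|\int \zeta(q)e\Big(\lambda\sum_i|p_i-q|\Big)d\nu_0(q)\Big|\prod_i d\mu_i(p_i)\gtrapprox1.$$
Apply Hölder's inequality with exponent $2k$, expand, and integrate in the $p_i$ first. The product over $i$ of the quantities in the conclusion then has mean $\gtrapprox1$. Each factor is at most $1$, so the lemma follows. ∎

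### 3.3 Counting phases without cancellation

Let $J_*$ be an interval of length $1/10$. Let $h(x,t)$ be positive on $[-1/10,1/10]\times J_*$, with $h^{\pm1}$ holomorphic and $O(1)$ on the complex $1/10$-neighbourhood of this rectangle. Let $\mathcal V$ consist of the functions $hP$, where $P$ is a real polynomial of degree at most $2m$ in each variable. Put
$$\|\psi\|_\omega=\sup\{|\psi(x,t)|:|x|\le\omega,\ t\in J_*\}.$$
Standard polynomial inequalities give, for $\psi\in\mathcal V$ and $0<\omega\le\omega'\le1/10$,
$$\|\psi\|_{\omega'}\lesssim(\omega'/\omega)^{2m}\|\psi\|_\omega,\qquad\|\partial_t\psi\|_\omega\lesssim\|\psi\|_\omega.\tag{7}$$

**Lemma 5.** *Fix $\gamma>0$. Let $\omega\le\lambda^{-\gamma}$, $1/\lambda\le\beta\le1$, $D\ge1$ and $\kappa\gtrapprox1$. Let $I\subset[-\omega,\omega]$ be an interval of length $\sim\omega$ containing $0$. Assume the following for $0\le i\le2m$.*

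- *The function $f_i$ is holomorphic on $|x|<\omega^{1/2}$, with values within $1/10$ of $J_*$. Moreover $f_i(I)\subset J_*$, and $|f_i-f_{i'}|\gtrapprox1$ on $I$ for $i\ne i'$.*
- *The measure $\mu_i$ has mass at most $1$ and lives on $\{(x,t)\in I\times J_*:|t-f_i(x)|\le\beta\}$. Its $x$-marginal gives mass at most $D\beta$ to intervals of length $\beta\omega$.*

*Let $\mathcal F\subset\mathcal V$ have $\|\cdot\|_\omega$-diameter at most $\kappa/(L\beta)$, and suppose $|\int e(\psi)\,d\mu_i|\ge\kappa$ for all $\psi\in\mathcal F$ and all $i$.*

*Then $\mathcal F$ splits into $\lessapprox D^{C_0}$ classes, with $C_0=C_0(m,\gamma)$, such that every difference $\psi$ of two members of a class satisfies*
$$\operatorname{osc}_{x\in I}\psi(x,f_i(x))\le1\ \text{ for all } i,\qquad\|\psi\|_\omega\lessapprox1+\|\psi\|_0 .$$

*Proof.* Fix $i$ and $\psi_0\in\mathcal F$. For $\psi\in\mathcal F$, the function $(\psi-\psi_0)(x,f_i(x))$ is holomorphic and $O(\lambda\omega^{-m})$ on $|x|<\omega^{1/2}$. So on $I$ it is within $1/\lambda$ of a real polynomial $P_\psi$ of degree at most $d=d(m,\gamma)$.

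By (7), $\psi-\psi_0=P_\psi(x)+O(\kappa/L)$ on $\operatorname{supp}\mu_i$. By Markov's polynomial inequality, $P_\psi$ varies by $O(\kappa/L)$ on intervals of length $\beta\omega$. Average the $x$-marginal of $e(\psi_0)\mu_i$ over such intervals. This gives a function $A$, independent of $\psi$, with
$$|A|\lesssim D,\qquad\Big|\frac1{|I|}\int_IA\,e(P_\psi)\Big|\ge\kappa/2 .$$

Van der Corput's lemma gives $|I|^{-1}|\int_Ie(P)|\lesssim(\operatorname{osc}_IP)^{-1/d}$ for polynomials of degree at most $d$. Suppose $r$ of the $P_\psi$ are $Z$-separated in the seminorm $\operatorname{osc}_I$. Summing with suitable phases and using Cauchy–Schwarz, we get
$$r^2\kappa^2\lesssim D^2(r+r^2Z^{-1/d}).$$
For $Z=(CD/\kappa)^{2d}$ this forces $r\lesssim(D/\kappa)^2$. A ball of radius $Z$ in this seminorm is covered by $O(Z^d)$ balls of radius $1/4$. Taking the common refinement over $i$ proves the first assertion.

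Since $0\in I$, a difference $\psi$ within a class is bounded by $1+\|\psi\|_0$ on all $2m+1$ graphs. Lagrange interpolation in $t$, followed by extrapolation from $I$ to $[-\omega,\omega]$, proves the second assertion. ∎

### 3.4 The distance function

Given a base point $q_0$, let $\Phi_q(p)$ be the Taylor polynomial of order $m$ of $q\mapsto|p-q|$ at $q_0$. The error is $O(|q-q_0|^{m+1})$. We have $\partial^\alpha|z|=P_\alpha(z)|z|^{1-2|\alpha|}$, with $P_\alpha$ homogeneous of degree $|\alpha|$. Hence
$$\Phi_q(p)=P(p)\,|p-q_0|^{1-2m},\qquad\deg P\le2m.\tag{8}$$

The functions $\partial^\alpha|z|$ are linearly independent on every open set avoiding the origin. Indeed, in complex notation, $\partial_z^i\partial_{\bar z}^j|z|$ is a nonzero multiple of $|z|z^{-i}\bar z^{-j}$.

**Lemma 6.** *For each $m$ there are $k\ge m$ and $C_1$ such that the following holds for small $\varrho$. Let $p_1,\dots,p_k\in U$ and $q_1,\dots,q_k\in V$ satisfy*
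$$|q_j-q_{j'}|\ge\varrho\ \ (j\ne j'),\qquad|\det(p_i-q_j,\,p_{i'}-q_j)|\ge\varrho\ \ (i\ne i',\ \text{all } j).$$
*Let $P_j$ be real polynomials of degree at most $2m$ with coefficients bounded by $1/\varrho$. Then*
$$\max_{i,j}\big|P_j(p_i)-|p_i-q_j|^{2m-1}\big|\ge\varrho^{C_1}.$$

*Proof.* The configurations form a compact set depending semialgebraically on $\varrho$. A positive semialgebraic function of $\varrho$ is bounded below by a power of $\varrho$ near $0$. So it suffices to show that the maximum cannot vanish. Suppose it does.

Write $\Delta_j(p)=|p-q_j|^2=(z-z_j)(z'-\bar z_j)$. Here $z,z'$ are the two complex linear forms $x\pm\sqrt{-1}\,y$, and the numbers $z_j=z(q_j)$ are distinct. The polynomials $P_j^2-\Delta_j^{2m-1}$ are nonzero, have degree at most $4m$, and vanish at every $p_i$.

By Bézout's inequality, their common zero set in $\mathbb C^2$ has $O_m(1)$ irreducible components. For large $k$, one component is therefore a curve $\Gamma$ containing two points $p_i,p_{i'}$. On the smooth projective model of $\Gamma$, the functions $z,z'$ are nonconstant and each $\Delta_j$ is a nonzero square.

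For all but $O_m(1)$ indices $j$, the following three conditions hold.

- The point $q_j$ is not a singular point of $\Gamma$.
- The number $z_j$ is neither a critical value of $z$ nor its value at a pole of $z'$.
- The number $\bar z_j$ is neither a critical value of $z'$ nor its value at a pole of $z$.

Fix such a $j$. Each zero of $z-z_j$ is simple. Since $\Delta_j$ is a square, it is also a zero of $z'-\bar z_j$, so it lies over $q_j$. At most one point lies over $q_j$. Thus $q_j\in\Gamma$ and $z$ has degree one. Likewise $z'$ has degree one.

Their simple poles must coincide, again because $\Delta_j$ is a square. So $z'$ is an affine function of $z$, and $\Gamma$ is a line through $p_i,p_{i'},q_j$. This contradicts the determinant condition. ∎

## 4. Proof of Proposition A

Take $n$ large in terms of $m$, and set
$$L=K,\qquad l=2m+1,\qquad\beta=b^{-l},\qquad\omega_j=b^j\delta,\qquad r=\lambda^{-1/m}.$$
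Let $j_1$ be least with $\omega_{j_1}\ge\lambda^{-1/(10m)}$. For large $n$, we have $\omega_l\le\lambda^{-1/4}$ and $\omega_{j_1}\le\lambda^{-1/(20m)}$.

**Step 1: regularising $\mu$.** Average over rotations and use (6). In some orthonormal coordinates $(x,t)$, at least half of $\mu$ then lies in $\delta\times K^{-1}$ grid boxes of mass at most $K^{-0.9}\delta$. Iterating, we split $\mu$ into $O(\log\lambda)$ such pieces and a remainder of mass at most $1/\lambda$.

Fix a piece. Let $I$ denote intervals in nested $x$-grids of lengths $\omega_j$, $0\le j\le j_1$. Let $J$ denote the $t$-intervals of length $1/K$, and divide each $J$ into intervals $J'$ of length in $[\beta/2,\beta]$.

Discard the points lying in some box $I\times J'$ of mass less than $\beta^2|I|$. Their total mass is $O(\beta)$. Classify the other points by the dyadic sizes of the masses of the boxes $I\times J'$ containing them.

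In all we obtain $(\log\lambda)^{O(1)}$ measures $\mu'$. Each comes with numbers $d_j\in[\beta^2,1]$ such that, for $|I|=\omega_j$,
$$\mu'(I\times J)\le K^{-0.9}\omega_j,\qquad\mu'(I\times J')\le d_j\omega_j,\tag{9}$$
and at most $2/d_j$ boxes $I\times J'\subset I\times J$ have positive $\mu'$-mass.

Redefine $S$ using one such $\mu'$, and write $S_Y$ for the integral over a set $Y$. It suffices to show that $A=\{|S|>K^{-4/5}\}$ has $\nu(A)\le K^{-3}$. Suppose not. We shall repeatedly shrink $A$, always keeping $\nu(A)\gtrapprox1$.

**Step 2: choosing a line.** For $q\in A$, choose a unimodular $\zeta$ with $\zeta S(q)=|S(q)|$. Apply Lemma 3 to
$$\Lambda(I)=\operatorname{Re}\zeta S_{I\times\mathbb R}(q)-K^{-4/5}|I|,$$
with roots the intervals of length $\omega_{j_1}$ meeting the projection of $U$. The total is at least $K^{-4/5}/2$, and $\Lambda(I)\le K|I|$. So the good leaves have total length at least $K^{-2}$.

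By Fubini we may shrink $A$ so that one point, which we take to be $x=0$, lies in a good leaf for every $q\in A$. Let $I_j\ni0$ be the grid interval of length $\omega_j$.

By (9), for each $q\in A$ and each $j$, at least $K^{0.1}/4$ intervals $J$ satisfy $|S_{I_j\times J}(q)|\ge K^{-2}\omega_j$. By pigeonholing, we fix pairwise nonadjacent intervals $J_{0j},\dots,J_{2m,j}$ that do so for every $q\in A$.

For each $q$, a proportion $\gtrsim K^{-2}$ of the boxes $I_j\times J'\subset I_j\times J_{ij}$ of positive mass satisfy $|S_{I_j\times J'}(q)|\gtrsim K^{-2}d_j\omega_j$. Choose one box of positive mass independently at random for each $(i,j)$. Some outcome works for a subset of $A$ of mass $\gtrapprox1$, and we pass to that subset.

Let $\mu_{ij}$ be the restriction of $\mu'/(d_j\omega_j)$ to the chosen box. Then
$$\Big|\int a(p)\mathcal K(p-q)\,d\mu_{ij}(p)\Big|\gtrapprox1\qquad(q\in A).$$
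For $j>l$, these measures satisfy the hypotheses of Lemma 5, with constant $f_i$, $\gamma=1/(20m)$ and $D_j=\max(1,3d_{j-l}/d_j)$. Their masses are $\gtrapprox1$, so $d_{j-l}/d_j\gtrapprox1$. The product therefore telescopes:
$$\prod_{l<j\le j_1}D_j\lessapprox\beta^{-2l}=b^{2l^2}.\tag{10}$$

**Step 3: localising $\nu$.** By (6) and averaging over rotations, there are orthonormal coordinates $(y,s)$ and a subset of $A$ of at least half its mass whose $y$-marginal gives mass $\lessapprox u$ to intervals of length $u\ge\delta$.

Some disc $B(q_0,r)$, with $q_0\in V$, carries mass $\gtrapprox r^2$ of this subset. Let $\nu_0$ be the normalised restriction, and take $q_0$ as the origin of $(y,s)$. Then
$$\nu_0\{|y-y_0|\le u\}\lessapprox u/r^2\qquad(u\ge\delta).\tag{11}$$

Replace the amplitude $|p-q|^{-1/2}$ by $|p-q_0|^{-1/2}$, with error $O(r)$. Apply Lemma 4 with $k=50m$, and fix the last $k$ points by Fubini. We obtain a set $\mathcal N$ of $k$-tuples, with $\nu_0^k(\mathcal N)\gtrapprox1$, for which
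$$\psi_{\mathbf q}=\lambda\sum_{v\le k}(\Phi_{q_v}-\Phi_{q_{k+v}})$$
satisfies $|\int e(\psi_{\mathbf q})\,d\mu_{ij}|\gtrapprox1$ for all $i,j$. The Taylor error here is $O(\lambda r^{m+1})=O(r)$. By (8), $\psi_{\mathbf q}\in\mathcal V$ with $h=|p-q_0|^{1-2m}$.

**Step 4: there are few phases.** The polynomial $\psi_{\mathbf q}/h$ has coefficients $O(\lambda)$. On $|x|\le\omega_l$, its terms of degree at least $5$ in $x$ are $o(1)$. Only $5(2m+1)$ coefficients remain. So the phases split into at most $\lambda^{11m}$ classes of $\|\cdot\|_{\omega_l}$-diameter at most $1$.

By (7), a class of $\|\cdot\|_{\omega_{j-1}}$-diameter at most $1$ has $\|\cdot\|_{\omega_j}$-diameter $O(b^{2m})=O(1/(b\beta))$. Lemma 5 splits it into $\lessapprox D_j^{C_0}$ classes of $\|\cdot\|_{\omega_j}$-diameter $\lessapprox1$. Since $\dim\mathcal V=O(1)$, a further split into $\lessapprox1$ parts makes this diameter at most $1$.

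Iterate up to $j_1$. The exponent $C_0$ does not depend on $n$. So by (10), for large $n$ there are at most $\lambda^{12m}$ final classes.

Each final class has $\|\cdot\|_{1/10}$-diameter $O(\lambda^{1/5})$, by (7). Now use the linear independence of the $\partial^\alpha|z|$. Any two tuples $\mathbf q,\mathbf q'$ in one class satisfy
$$\Big|\sum_{v\le k}Q(q_v)-\sum_{v\le k}Q(q'_v)\Big|\lesssim\lambda^{-4/5}\tag{12}$$
for every polynomial $Q$ of degree at most $m$ with coefficients $O(1)$.

**Step 5: a small polynomial.** Let $\mathcal P$ be spanned by the monomials $y^is^j$ with $i\le m/100$ and $j\le5000$. Then $\dim\mathcal P>k$. For a tuple $\mathbf q$ and each $v\le k$, choose $P_v\in\mathcal P$ with largest coefficient of modulus $1$, vanishing at the other $k-1$ points and depending only on them. Call $\mathbf q$ *regular* if $|P_v(q_v)|>\lambda^{-1/10}$ for all $v$.

Let $\mathbf q$ be regular, and let $\mathbf q'$ be a fixed representative of its class. By (12) with $Q=P_v^2$, some entry $q'$ of $\mathbf q'$ has $P_v(q')^2\gtrsim\lambda^{-1/5}$. By (12) with $Q(q)=P_v(q)^2|q-q_v|^2$, that entry satisfies $|q'-q_v|\lesssim\lambda^{-3/10}$. Both test polynomials have degree at most $m$.

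By (11), the regular tuples in one class therefore have measure $O(\lambda^{-k/4})$. All the regular tuples in $\mathcal N$ have measure $O(\lambda^{12m-k/4})=O(\lambda^{-m/2})$. So the irregular tuples have measure $\gtrapprox1$. By Fubini, some normalised $P\in\mathcal P$ satisfies
$$\nu_0\{|P|\le\lambda^{-1/10}\}\gtrapprox1.$$

**Step 6: from the polynomial to an arc.** By factorisation, a one-variable polynomial $\pi$ of degree at most $d$ satisfies
$$|\pi(y)|\gtrsim_d\|\pi\|\min(1,\operatorname{dist}(y,\text{roots of }\pi))^d\qquad(|y|\le1),\tag{13}$$
where $\|\pi\|$ is the largest modulus of a coefficient.

Write $P=\sum \pi_j(y)s^j$ and fix $j$ with $\|\pi_j\|=1$. There is a set $Z\subset\mathbb C$ of $O(1)$ points, containing the roots of $\pi_j$, with two properties. Off $Z$, the roots of $P(y,\cdot)$ are locally holomorphic in $y$. Off $Z$, the nonconstant roots omit the values $2$ and $3$. To construct $Z$, take for each irreducible factor of $P$, other than $s-2$ and $s-3$, the zeros of its leading coefficient, its discriminant, and its values at $s=2,3$.

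Discard the points with $\operatorname{dist}(y,Z)\le10r^3$. By (11), their $\nu_0$-measure is $\lessapprox r$, which is negligible. At the other points, (13) gives $|\pi_j(y)|\gtrsim\lambda^{-3/100}$. If also $|P(y,s)|\le\lambda^{-1/10}$, then (13) in the variable $s$ puts $s$ within $O(\lambda^{-7/500000})\le\tau$ of a root.

Cover the remaining values of $y$ by $O(r^{-2})$ intervals of radius $r^3=\lambda^{-\eta}$. The roots are holomorphic on the concentric complex discs of radius $9r^3$. Each relevant root has modulus at most $1$ somewhere on its interval. By Schottky's theorem it is $O(1)$ on the disc of radius $2r^3$.

Replacing a root $f$ by $\frac12(f(y)+\overline{f(\bar y)})$, we obtain $O(r^{-2})$ $\eta$-arcs of total $\nu_0$-measure $\gtrapprox1$. One of them has $\nu$-mass $\gtrapprox r^4$, which exceeds $r^6=\lambda^{-2\eta}$. This contradicts the hypothesis. ∎

## 5. Proof of Proposition B

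In this section $m=2\cdot10^5$, $n$ is a large absolute constant, and
$$L=\lambda^\eta,\qquad M=\tau^{-1/10},\qquad\beta=M^{-3},\qquad\omega_j=b^jM^3\delta.$$
Let $j_1$ be largest with $\omega_{j_1}\le1/b$. Centre $V$ at $0$ and $U$ at $(0,1)$. The letter $J$ now denotes the horizontal slabs of height $1/K$ in a grid; at most $K$ of them meet $U$.

Suppose for contradiction that $\int|S|\,d\nu>K^{-0.7}\mathfrak m$.

**Step 1: transversality.** Assign each $p\in\operatorname{supp}\mu$ to one of its arcs. Let $\ell_p$ be the tangent line to that arc's graph at the $y$-coordinate of $p$.

Divide $V$ into squares $V'$ of side $1/K$. For $q\in V'$, let $\mu_q$ be the restriction of $\mu$ to $\{p:\operatorname{dist}(\ell_p,V')\ge1/K\}$. It depends only on $V'$. The strip bound for $\nu$ gives
$$\int\|\mu-\mu_q\|\,d\nu(q)\lesssim\mathfrak m/K.\tag{14}$$

Use polar coordinates $(\theta,t)$ about $q$. At each retained point, the derivative of $\theta$ along the graph has modulus $\gtrsim1/K$. Cauchy's estimates and the inverse function theorem give the following.

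**(G)** The support of $\mu_q$ is covered by $\lessapprox1$ sets $\{|\theta-\theta_1|\le u_1,\ |t-f(\theta)|\lessapprox\tau\}$. Here $u_1\gtrapprox1$, and $f$ is holomorphic and $O(1)$ on $|\theta-\theta_1|<2u_1$ and real on the real axis.

**Step 2: directions are spread out.** We construct a set $G$ of pairs $(p,q)$, with $p\in\operatorname{supp}\mu_q$, whose complement has $d\mu_q\,d\nu$-measure $O(K^{-20})$ and which satisfies
$$\mu\{p:(p,q)\in G,\ \arg(p-q)\in I\}\lessapprox|I|\qquad\text{for all } q \text{ and all }|I|\ge\delta.\tag{15}$$

By (G), the part of $\operatorname{supp}\mu_q$ in a sector with vertex $q$ and angle at most $\tau$ is covered by $\lessapprox1$ discs of radius $\tau$. So (15) holds for $|I|\ge\tau$ without deleting any pairs.

Suppose (15) holds for $|I|\ge u$, and put $u'=\max(\tau u,\delta)$. Let $T_u(p,q)$ be the $u$-neighbourhood of the line $pq$. By (6),
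$$\iint_G\nu(T_u(p,q))\,d\mu\,d\nu\lessapprox\iint\frac{u}{u+|q-q'|}\,d\nu\,d\nu\lessapprox u.$$
Delete the pairs with $\nu(T_u(p,q))>L^Cu$. For large $C$ they have measure at most $K^{-20}$. Now, for each $p$, the surviving $q$ in a sector with vertex $p$ and angle $\phi\ge u$ have mass $\lessapprox\phi$. Hence
$$\iint_G\mu\big(T_{u'}(p,q)\cap B(p,2\tau)\big)\,d\mu\,d\nu\lessapprox\iint\frac{u'}{u'+|p-p'|}\,d\mu\,d\mu\lessapprox u'.$$
Delete in the same way the pairs where this integrand exceeds $L^Cu'$. The covering by $\tau$-discs then gives (15) for $|I|\ge u'$. At most $10^5$ iterations reach the scale $\delta$.

**Step 3: no single slab dominates.** Take nested grids of angular intervals $I$ of lengths $\omega_0,\dots,\omega_{j_1}$, covering $|\theta-\pi/2|\le1/5$. Put
$$S_{I,J}(q)=\int_{p\in J,\ \arg(p-q)\in I}a(p)\mathcal K(p-q)\,d\mu_q(p),\qquad S_I=\sum_JS_{I,J}.$$
We claim that
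$$\int\sum_{|I|=\omega_0}\max_J|S_{I,J}|\,d\nu\lesssim K^{-3/4}\mathfrak m\log\lambda.\tag{16}$$

Let $\chi$ be a smooth cutoff on $S^1$, equal to $1$ for $|\theta-\pi/2|\le1/10$ and supported in $|\theta-\pi/2|\le1/5$. Split it smoothly as $\chi=\sum\varphi_\vartheta$, with $\varphi_\vartheta\ge0$ adapted to an arc of length $O(\delta)$ centred at $\vartheta$. Define
$$\mathcal K_\vartheta(z)=e^{i\pi/4}\lambda^{1/2}E\varphi_\vartheta(\lambda z).$$
For $z\in U-V$, stationary and nonstationary phase give
$$\sum_\vartheta\mathcal K_\vartheta(z)=\mathcal K(z)+O(1/\lambda),\qquad|\mathcal K_\vartheta(z)|\lesssim(1+|\arg z-\vartheta|/\delta)^{-10}.\tag{17}$$

Let $F_{\vartheta,J}(q)=\int_Ja(p)\mathcal K_\vartheta(p-q)\,d\mu$ and $g_J(\xi)=\int_Ja(p)e(\lambda p\cdot\xi)\,d\mu$. Let $T$ run over a tiling by strips of width $\delta$ in direction $\vartheta$. The standard local constancy estimate and Plancherel's theorem give
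$$\sum_T\sup_{T\cap V}|F_{\vartheta,J}|^2\lesssim\lambda^{1/2}\|\varphi_\vartheta g_J\|_2^2 .$$

The kernel $E\chi(\lambda(p-p'))$ is $O((1+\lambda|p-p'|)^{-1/2})$. It is negligible when $p,p'$ lie in one slab and $|p-p'|>10/K$, because the phase is then nonstationary. So the second condition in (1) gives
$$\sum_J\int\chi|g_J|^2d\sigma\lesssim\lambda^{-1/2}K^{-3/2}\mathfrak m\log\lambda.$$
Also $\sum_{\vartheta,T}\nu(T)^2\lesssim\mathfrak m\log\lambda$, by (6). Cauchy–Schwarz now yields
$$\int\sum_\vartheta\max_J|F_{\vartheta,J}|\,d\nu\lesssim K^{-3/4}\mathfrak m\log\lambda.$$

Finally, compare $S_{I,J}$ with $\sum_{\vartheta\in I}F_{\vartheta,J}$. By (17), the total error is bounded by a constant times the sum of three terms:

- the quantity $1/M$;
- the left side of (14);
- the measure of the retained pairs whose direction is within $M\delta$ of an endpoint of an interval of length $\omega_0$ in the grid.

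By Step 2, the last term is $O(K^{-20})+L^CM^{-2}$. This proves (16).

**Step 4: choosing a direction.** Write $\mu_q(I)$ for the $\mu_q$-mass of the sector $\arg(p-q)\in I$. Write $\mu_q^{\rm bad}(I)$ for the part of this mass with $(p,q)\notin G$. Choose a unimodular $\zeta(q)$ making $\zeta(q)\sum_{|I|=\omega_0}S_I(q)$ nonnegative. On leaves define
$$\Lambda_q(I)=\operatorname{Re}\zeta(q)S_I(q)-10m\max_J|S_{I,J}(q)|-K^{-2}\big(|I|+\mu_q(I)\big)-K^{10}\mu_q^{\rm bad}(I),$$
and extend it additively. By (14), (16) and $\mathfrak m\ge1/K$, its total over all leaves has $\nu$-integral at least $K^{-2}$.

If $\Lambda_q(I)>0$ at a node, then the displayed expression is also positive at that node, since the maximum is subadditive. As $|S_I|\le2\mu_q(I)$, it follows from (15) that
$$\tfrac12K^{-2}|I|\le\mu_q(I)\lessapprox|I|,\qquad\mu_q^{\rm bad}(I)\le2K^{-10}\mu_q(I).\tag{18}$$
Moreover, at least $10m$ slabs satisfy $|S_{I,J}(q)|\ge K^{-3}\mu_q(I)$.

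By Lemma 3 and (18), the pairs $(q,\theta)$ with $\theta$ in a good leaf have $d\nu\,d\theta$-measure $\gtrapprox1$. By (6), we may also require that the $\delta$-neighbourhood of the line through $q$ in direction $\theta$ has $\nu$-mass $\lessapprox\delta$.

Fubini and pigeonholing now give a direction $\theta_0$ and a set $A$ inside one square $V'$, with $\nu(A)\gtrapprox1$, such that $(q,\theta_0)$ has these properties for all $q\in A$. Let $I_j\ni\theta_0$ have length $\omega_j$. We may further fix numbers $d_j$ and pairwise nonadjacent slabs $J_{0j},\dots,J_{2m,j}$ such that
$$d_j\le\mu_q(I_j)\le2d_j,\qquad|S_{I_j,J_{ij}}(q)|\ge K^{-3}d_j\qquad(q\in A).\tag{19}$$

**Step 5: a thin cluster.** Tile the plane by $M\delta\times\tau$ rectangles with long side in direction $\theta_0$. The arcs carrying $\nu$ are covered by $\lessapprox1/\tau$ discs of radius $\tau$, so they meet $\lessapprox1/(M\delta)$ rectangles. After discarding at most half the mass of $A$, every rectangle that meets $A$ meets it in mass $\gtrapprox M\delta$.

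Fix **any** $q_0\in A$. Let $\nu_0$ be the normalised restriction of $\nu|_A$ to its rectangle. Let $s$ and $y$ be the coordinates of $q-q_0$ along and across the direction $\theta_0$. Then $|s|\le\tau$ and $|y|\le M\delta$ on $\operatorname{supp}\nu_0$, and
$$\nu_0\{|y-y_0|\le\delta\}\lessapprox1/M\quad\text{for all }y_0.\tag{20}$$

We next remove the dependence on $q$ of the domains of integration in (19). Let $I_j^-$ be $I_j$ with end segments of length $\omega_j/M$ deleted. Put
$$W_{ij}=\{p\in J_{ij}:(p,q_0)\in G,\ \arg(p-q_0)\in I_j^-\}.$$

For $q\in\operatorname{supp}\nu_0$ we have $\mu_q=\mu_{q_0}$. If either of $\arg(p-q)$ and $\arg(p-q_0)$ lies in $I_j$, the two differ by $O(M\delta+\tau\omega_j)=O(\omega_j/M^2)$. So $W_{ij}$ lies in the domain of $S_{I_j,J_{ij}}(q)$.

Any other point of that domain either has $\arg(p-q)$ within $2\omega_j/M$ of an endpoint of $I_j$, or is counted by $\mu^{\rm bad}_{q_0}(I_j)$. By (15) and (18), such points have mass at most $L^C\omega_j/M+O(K^{-10}d_j)$. This is negligible in (19). Hence
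$$\Big|\int_{W_{ij}}a(p)|p-q_0|^{-1/2}e(\lambda|p-q|)\,d\mu(p)\Big|\gtrapprox\omega_j\qquad(q\in\operatorname{supp}\nu_0).$$

Split $W_{ij}$ among the sets in (G) for $q_0$. By pigeonholing, the same inequality holds with a fixed piece $Z_{ij}$ in place of $W_{ij}$, after restricting $\nu_0$ to a set of measure $\gtrapprox1$ and renormalising. This preserves (20). We have $\omega_j\lessapprox\mu(Z_{ij})\lessapprox\omega_j$. Let $\mu_{ij}$ be the normalised restriction of $\mu$ to $Z_{ij}$.

Use polar coordinates about $q_0$, and put $\phi=\theta-\theta_0$ and $x=\tan(\phi/2)$. Take
$$J_*=[0.95,1.05],\qquad h=t^{1-m}(1+x^2)^{-m}.$$
Then $\mathcal V$ contains the constants and all the $\Phi_q$. For each $j$, the measures $\mu_{ij}$ satisfy the hypotheses of Lemma 5 with $\gamma=1/(2n)$ and $D\lessapprox1$. The graphs come from (G), their separation comes from the nonadjacent slabs, and the density bound is (15), since $\beta\omega_j\ge\delta$.

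**Step 6: a phase that is large but nearly constant along the curves.** Apply Lemma 4 with $k=1$. The Taylor error $O(\lambda\tau^{m+1})$ is negligible. So for a set of pairs $(q,q')$ of measure $\gtrapprox1$, the function
$$\psi_{q,q'}=\lambda(\Phi_q-\Phi_{q'}+s-s')$$
satisfies $|\int e(\psi_{q,q'})\,d\mu_{ij}|\ge\kappa$ for all $i,j$, where $\kappa\gtrapprox1$.

We have
$$|p-q|=t-s\cos\phi-y\sin\phi+\frac{(y\cos\phi-s\sin\phi)^2}{2t}(1+O(\tau)).$$
Since $\tau M^6\le1$, it follows that for $|x|\le\omega_0$,
$$\psi_{q,q'}=-\lambda(y-y')\phi+\frac{\lambda(y^2-y'^2)}{2t}+O(1).\tag{21}$$
In particular $\|\psi_{q,q'}\|_0\lesssim M^2$.

By (20) we may assume $|y-y'|\gtrapprox M\delta$. Now confine $y-y'$ to one interval of length $L^{-C}\delta$, keeping a set of pairs of measure $\gtrapprox1/M$. By (21), the resulting family has $\|\cdot\|_{\omega_0}$-diameter $O(L^{-C}M^3+M^2)$. For large $C$ this is at most $\kappa/(L\beta)$.

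Apply Lemma 5 and keep the class of largest measure. Its $\|\cdot\|_{\omega_0}$-diameter is $\lessapprox M^2$. By (7), its $\|\cdot\|_{\omega_1}$-diameter is $\lessapprox b^{2m}M^2$, which is at most $\kappa/(L\beta)$ for large $n$. So we can repeat the argument at $j=1,\dots,j_1$.

We end with a set of pairs of measure $\gtrapprox1/M$. Every difference $\psi$ of two of their phases has oscillation at most $1$ on each graph at level $j_1$, and satisfies $\|\psi\|_{\omega_{j_1}}\lessapprox M^2$.

In this final set, $y$ determines $y'$ to within $\delta$. By (20), the points $q$ that occur have $\nu_0$-measure $\gtrapprox1$. By (20) again, two of the pairs have $|y_1-y_2|\gtrapprox M\delta$. For these pairs,
$$(y_1^2-y_1'^2)-(y_2^2-y_2'^2)=2(y_1-y_1')(y_1-y_2)+O(M\delta^2).$$
By (21), the difference $\psi$ of their phases satisfies
$$\psi(0,t)=A_0/t+O(1),\qquad |A_0|\gtrapprox M^2.$$

By the oscillation bound and (7), $\psi=A_0/f_i(0)+O(1)$ throughout $Z_{ij_1}$, where $f_i$ is the corresponding graph. The two values for $i=0,1$ differ by $\gtrapprox M^2$.

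By (8), $\psi=P(p)|p-q_0|^{1-2m}+\text{const}$ with $\deg P\le2m$. This representation is unique, because $|z|^{2m-1}$ is not a polynomial. Since $\omega_{j_1}\ge b^{-2}$, (7) shows that the coefficients of $P$ are $\lessapprox b^{4m}M^2$.

On at least one of $Z_{0j_1}$ and $Z_{1j_1}$, we have $P(p)|p-q_0|^{1-2m}=A_1+O(1)$ with $|A_1|\gtrapprox M^2$. Dividing by $A_1$, we have proved the following.

> For every $q\in A$ there are a set $Z(q)\subset\{p:(p,q)\in G\}$ with $\mu(Z(q))\gtrapprox b^{-2}$, and a real polynomial $P_q$ of degree at most $2m$ with coefficients $\lessapprox b^{4m}$, such that
> $$\big|P_q(p)-|p-q|^{2m-1}\big|\le1/M\qquad(p\in Z(q)).$$

**Step 7: the contradiction.** Take $k$ and $C_1$ from Lemma 6; they do not depend on $n$. The set $\{(p,q):q\in A,\ p\in Z(q)\}$ has $\mu\times\nu$-measure at least $b^{-3}$. Two applications of Hölder's inequality show that the tuples with $p_i\in Z(q_j)$ for all $i,j\le k$ have $\mu^k\times\nu^k$-measure $\gtrsim b^{-3k^2}$.

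Put $\varrho=b^{-4k^2}$, which exceeds $\delta$ for large $n$. By the disc bound for $\nu$ and by (15), those of these tuples that violate a separation condition of Lemma 6 have measure $\lessapprox\varrho$. So some tuple satisfies both conditions. The coefficients of the $P_{q_j}$ are at most $1/\varrho$, so Lemma 6 gives
$$\lambda^{-10^{-6}}=M^{-1}\ge\varrho^{C_1}\ge\lambda^{-4k^2C_1/n}.$$
This is false once $n>4\cdot10^6k^2C_1$.

With $n$ now fixed, choose $\eta_0$ small enough for the convention of §3.1 to hold. This proves Proposition B, and with it Theorems 2 and 1. ∎
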